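\documentclass{article}
\usepackage[text={160mm,232mm},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\ol}{\overline}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conj}[equation]{Conjecture}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{#3}
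\theoremstyle{named}
\newtheorem*{namedtheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}

\title{Automorphisms and virtual automorphisms\\ of congruence and noncongruence modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finite index subgroup, congruence or not, of the modular group or of another triangle group. We prove that all automorphisms of the compact curve $X_\Gamma$ are modular, provided that its Belyi map has good reduction at a suitable prime $p$ and that cusps and elliptic points account for less than a fraction $1/p$ of its area. The same holds for isomorphisms between two such curves. The proof recovers the cusps from a canonical lift of Frobenius and uses no Hecke operators. We then treat finite \'etale correspondences of arbitrary degree. These are all modular for congruence subgroups of large genus, which strengthens and proves a conjecture of Dose, Lido and Mercuri, and for Belyi curves whose monodromy group is of Lie type over a large field.
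\end{abstract}

\section{Introduction}

A complex projective curve of genus $g\ge2$ has at most $84(g-1)$ automorphisms, but it can be hard to find them, even when the curve is described explicitly. A common description is as the compactification $X_\Gamma$ of a quotient $\Gamma\backslash\HH$, where $\Gamma$ has finite index in $\PSL_2(\ZZ)$ or in another triangle group $\Delta$. By Belyi's theorem, every curve over $\ol\QQ$ arises in this way.

The normalizer of $\Gamma$ acts on $X_\Gamma$. The automorphisms obtained in this way are called \emph{modular}, and they are exactly those that respect the cusps and the elliptic points. The others are called \emph{exceptional}. The basic question is therefore:
\[
\text{does the compact curve $X_\Gamma$ remember its cusps and elliptic points?}
\]

For congruence subgroups, this has been answered one family at a time. The curve $X_0(n)$, when of genus at least $2$, has exceptional automorphisms only for $n=37,63,108$ \cite{Ogg77,KM88,Elk90,Har11}. Cartan curves are treated in \cite{DLM22}, Atkin--Lehner quotients in \cite{BG21}, and Shimura curves in \cite{KR08}. Recently, Dose, Lido and Mercuri \cite{DLM26} excluded exceptional automorphisms for all geometrically connected modular curves of prime level larger than $311$, and conjectured that there are none in any level once the genus is large. Their method rests on Hecke operators and on the endomorphisms of modular Jacobians.

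These tools are not available for other subgroups. When there are no cusps or elliptic points, all automorphisms are modular, and the coincidences among the curves $X_\Gamma$ are governed by commensurators (see, e.g., \cite{GTW12}). Beyond that case we know of no general criterion. Large genus is not enough: there are noncongruence curves of arbitrarily large genus with exceptional automorphisms (Proposition \ref{prop:examples}).

In this article, we treat congruence and noncongruence subgroups of all triangle groups together. The relevant invariant is the \emph{defect}
\[
\delta(\Gamma):=\frac{\deg D_\Gamma}{2g-2+\deg D_\Gamma},\qquad D_\Gamma:=\sum_{s\in X_\Gamma}\Big(1-\frac1{m_s}\Big)s,
\]
where $m_s$ is the order of the stabilizer in $\Gamma$ of a point above $s$, so that $m_s=\infty$ at a cusp. For $g\ge 2$, the defect is the proportion of hyperbolic area that is lost in passing from $\Gamma\backslash\HH$ to the compact curve. Let $M_\Delta$ be twice the least common multiple of the orders of the torsion elements of $\Delta$. Our main result is the following.

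\begin{namedtheorem}[Theorem \ref{thm:main}]
For $i=1,2$, let $\Gamma_i$ be a finite index subgroup of a triangle group $\Delta_i$. Suppose that there is a prime $p$ such that, for both $i$, we have $p\equiv1\pmod{M_{\Delta_i}}$, the group $\Gamma_i$ has good reduction at $p$, and $\delta(\Gamma_i)<1/p$. Then every isomorphism $X_{\Gamma_1}\to X_{\Gamma_2}$ is induced by an element of $\PSL_2(\RR)$ conjugating $\Gamma_1$ to $\Gamma_2$.
\end{namedtheorem}

Good reduction holds whenever $p$ does not divide the order of the monodromy group, so the hypotheses can be checked on a permutation triple. For a subgroup of index $d$ in $\PSL_2(\ZZ)$ with $c$ cusps and $e_2,e_3$ elliptic points of orders $2,3$, the numerical conditions are $p\equiv 1\pmod{12}$ and $c+\frac12e_2+\frac23e_3<\frac d{6p}$.

The defect does not change in \'etale covers. This gives access to \emph{virtual automorphisms}, that is, to finite \'etale correspondences $X_\Gamma\leftarrow Y\to X_\Gamma$ of any degree. Even when $\Gamma$ is a congruence subgroup, $Y$ is in general a noncongruence curve. Theorem \ref{thm:virtual} is a criterion for all virtual automorphisms to be modular, and it has the following consequences.
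\begin{itemize}
\item For a congruence subgroup of $\PSL_2(\ZZ)$ of large genus and any level, all virtual automorphisms of $X_\Gamma$ are modular, and the cocompact group uniformizing $X_\Gamma$ is not arithmetic (Theorem \ref{thm:congruence}). The case of degree one is \cite[Conjecture 1.1]{DLM26}.
\item If the monodromy group of a Belyi map on a curve of genus at least $2$ is almost simple of Lie type, over a field that is large in terms of the rank, then all virtual automorphisms of the curve are modular for a suitable triangle group (Corollary \ref{cor:lie}). There is no condition on the ramification or on the permutation action.
\end{itemize}

The idea of the proof is as follows. The pair $(X_\Gamma,D_\Gamma)$ carries a canonical lift of Frobenius, with poles at ``supersingular'' points. Lifts of this kind go back to Dwork \cite{Dwo69} and Ihara \cite{Iha74}, and they are central in Mochizuki's theory \cite{Moc96}; see also \cite{BW06,LSYZ19}. The new observation is that, when $\delta(\Gamma)<1/p$, the lift has so few poles that it is determined by the \emph{unmarked} curve. The divisor $D_\Gamma$ can then be read off from it.

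We do not know how to remove the hypothesis of good reduction. In particular, our results say nothing about most subgroups with full symmetric monodromy, and we leave the following open.

\begin{conj}
There is $\delta_0>0$ such that $X_\Gamma$ has only modular automorphisms for every finite index subgroup $\Gamma<\PSL_2(\ZZ)$ with $\delta(\Gamma)<\delta_0$.
\end{conj}

In Section \ref{sec:frob} we construct the Frobenius lift. In Section \ref{sec:aut} we prove its uniqueness and the main theorem. Section \ref{sec:virtual} deals with virtual automorphisms, and Section \ref{sec:families} with explicit families.

\subsection*{Notation and conventions}

We write $\Delta=\Delta(m_0,m_1,m_\infty)<\PSL_2(\RR)$ for a triangle group, where $m_i\in\{2,3,\dots,\infty\}$ and $\chi:=1-\sum 1/m_i$ is positive. Then $1/42\le\chi\le1$. The modular group is $\Delta(3,2,\infty)$, with $M_\Delta=12$. The image of $\Gamma(2)$ in it is $\Delta(\infty,\infty,\infty)$, with $M_\Delta=2$.

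Throughout, $\Gamma<\Delta$ has finite index $d$, and $g$ is the genus of $X_\Gamma$. The map $\beta\colon X_\Gamma\to X_\Delta=\PP^1$ is branched only over $0,1,\infty$. Its monodromy group $G$ is the image of $\Delta$ in the permutations of $\Delta/\Gamma$. A point $s$ over $i\in\{0,1,\infty\}$ with ramification index $e$ has $m_s=m_i/e$, and
\[
2g-2+\deg D_\Gamma=d\chi .
\]
Thus $\delta(\Gamma)<1/p$ is equivalent to $(p-1)\deg D_\Gamma<2g-2$, and it forces $g\ge2$.

The letter $p$ denotes an odd prime, $W$ is the ring of Witt vectors of $\ol\FF_p$, and a bar denotes reduction modulo $p$. We fix an isomorphism of $\CC$ with an algebraic closure of $W[1/p]$. At the sections $0,1,\infty$ of the $z$-line $\PP^1_W$ we use the parameters $x=z,\ 1-z,\ 1/z$.

We say that $\Gamma$ has \emph{good reduction} at $p$ if $\beta$ comes from a finite morphism $\cX\to\PP^1_W$, with $\cX$ smooth over $W$, that is \'etale away from $0,1,\infty$ and that above these sections has the form $x=y^e$, $p\nmid e$, on completed local rings. This holds if $p\nmid|G|$ (\cite[Exp.~XIII]{SGA1}; see also \cite{Bec89}).

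\section{Frobenius lifts on modular curves}\label{sec:frob}

The local constructions below are explicit forms of Mochizuki's renormalized Frobenius pull-back and of Ihara's invariant Schwarzian. We give full proofs, since we need elliptic points and precise bounds on poles.

Let $\cX$ be a smooth proper curve over $W$, and let $T$ and $\Omega$ be the tangent and cotangent bundles of its special fiber $X_0$. For a closed point $P\in X_0$, let $R=R_P$ be the completed local ring of $\cX$. A \emph{parameter} is an element $x\in R$ whose reduction is a uniformizer, so that $R=W[[x]]$. Let $E=E_P$ be the $p$-adic completion of $R[1/x]$. A prime denotes $d/dx$.

A \emph{Frobenius lift} is a ring endomorphism that reduces to $f\mapsto f^p$. We consider lifts of $R$, of $E$, and of the $p$-adically completed structure sheaf of $\cX$ over a non-empty open set $U\subset X_0$. Given an \'etale coordinate $x$, a lift is determined by
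\[
\Phi(x)=x^p+pt,
\]
where $t$ is arbitrary. A lift on $U$ induces a lift of every $E_P$, and it extends across $P$ if it preserves $R_P$. We use two standard constructions.
\begin{itemize}
\item If $\Phi_1\equiv\Phi_2\pmod{p^n}$ with $n\ge1$, then $(\Phi_1-\Phi_2)/p^n$ reduces to a derivation along Frobenius, that is, to a section of $T^{\otimes p}$. Its coefficient in the coordinate $x$ is the reduction of $(\Phi_1(x)-\Phi_2(x))/p^n$.
\item Put $\lambda:=\Phi(x)'/p=x^{p-1}+t'$. The map $\Phi^*/p$ on differentials reduces to the section $\lambda_\Phi:=\ol\lambda\,(dx)^{1-p}$ of $\Omega^{\otimes(1-p)}$. It depends only on $\Phi$ modulo $p^2$. It is not zero, since $x^{p-1}$ is not a derivative in characteristic $p$.
\end{itemize}

\subsection{Supersingular points}

A \emph{projective connection} is a differential equation $y''=Qy$, where $Q$ changes with the coordinate by the rule
\begin{equation}\label{eq:change}
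Q_1=Q\,(dx/dx_1)^2-\tfrac12\{x,x_1\}
\end{equation}
and $\{\,,\}$ is the Schwarzian derivative. The difference of two projective connections is a quadratic differential. For a lift $\Phi$ of $E$ we put
\begin{equation}\label{eq:pullback}
\Phi^*Q:=\Phi(Q)\,\Phi(x)'^{\,2}-\tfrac12\{\Phi(x),x\}
=p^2\lambda^2\Phi(Q)+\tfrac14(\lambda'/\lambda)^2-\tfrac12(\lambda'/\lambda)' .
\end{equation}
By the chain rule for the Schwarzian, this is compatible with \eqref{eq:change}.

Now let $Q\in R$. Let $V=Ry\oplus Ry'$, with the connection $\nabla y=y'$, $\nabla y'=Qy$, and let $V^+=Ry+pV$. For two lifts $\Phi_1,\Phi_2$, Taylor's formula
\[
\Phi_1^*v\longmapsto\sum_{j\ge0}\frac{(\Phi_1(x)-\Phi_2(x))^j}{j!}\,\Phi_2^*(\nabla^jv)
\]
converges, since $p$ is odd. It defines a horizontal isomorphism $\Phi_1^*V\to\Phi_2^*V$ over $E$, and over $R$ if both lifts preserve $R$. These isomorphisms are transitive and independent of $x$ (see \cite{Kat73}). They are the identity modulo $p$, so they identify $\Phi_1^*V^+$ with $\Phi_2^*V^+$.

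Let $\Phi_0$ be the lift $x\mapsto x^p$. Then $\Phi_0^*V^+$ has the basis $Y=\Phi_0^*y$, $Z=p\Phi_0^*y'$. Write $\nabla^jy=c_jy+s_jy'$, where $c_j$ and $s_j$ are polynomials over $\ZZ$ in $Q$ and its derivatives. If $\Phi(x)=x^p+pt$, then $\Phi^*y$ corresponds to $C(t)Y+S(t)Z$, where
\[
C(t)=1+\sum_{j\ge2}\frac{p^j}{j!}\Phi_0(c_j)\,t^j,\qquad
S(t)=t+\sum_{j\ge2}\frac{p^{j-1}}{j!}\Phi_0(s_j)\,t^j .
\]
Put $e_Q(t):=S(t)/C(t)$. For $j\ge2$, the numbers $p^{j-1}/j!$ lie in $p\ZZ_p$ and tend to $0$. Hence $e_Q(t)\equiv t\pmod p$, and
\begin{equation}\label{eq:eQ}
Q_1\equiv Q_2,\ \ t_1\equiv t_2\pmod{p^n}\quad\Longrightarrow\quad
e_{Q_1}(t_1)-e_{Q_2}(t_2)\equiv t_1-t_2\pmod{p^{n+1}}.
\end{equation}
In particular, $e_Q$ is an isometric bijection of $E$.

\begin{defi}
Let $Q\in R$. A lift $\Phi$ of $E$ is \emph{$Q$-supersingular} if $e_Q(t)=1/\xi$ for a parameter $\xi$ of $R$.
\end{defi}

\begin{lem}\label{lem:ss}
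This notion does not depend on the parameter $x$. If $\Phi$ is $Q$-supersingular, then $\ol t$ has a simple pole and $\Phi^*Q\in R$.
\end{lem}
\begin{proof}
We have $\ol t=1/\ol\xi$, which has a simple pole. In fact, the definition is equivalent to the following two conditions together:
\begin{itemize}
\item the reduction of $(\Phi-\Phi_0)/p$ has a simple pole;
\item the line $E\,\Phi^*y\subset E\otimes\Phi_0^*V^+$ is spanned by a member of an $R$-basis of $\Phi_0^*V^+$.
\end{itemize}
Indeed, if $aY+bZ$ is such a member, then $\ol b/\ol a=\ol t$ has a simple pole, so $b$ is a unit and $\xi=a/b$ is a parameter. Neither condition changes when $\Phi_0$ is replaced by another lift of $R$. Moreover, in another parameter $x_1$, the connection \eqref{eq:change} gives the same triple $(V,\nabla,Ry)$, with the generator $(dx_1/dx)^{1/2}y$. This proves the independence.

For the last claim, recall that if a cyclic vector $f$ of a rank two module with connection satisfies $\nabla^2f=a\nabla f+bf$, then $b+a^2/4-a'/2$ depends only on the line spanned by $f$. For $f=\Phi^*y$ we have $a=\lambda'/\lambda$ and $b=p^2\lambda^2\Phi(Q)$, so this invariant is $\Phi^*Q$. We may compute it instead with $f=\xi Y+Z$. Since
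\[
\nabla Y=x^{p-1}Z,\qquad \nabla Z=p^2x^{p-1}\Phi_0(Q)\,Y,
\]
we have $f\equiv Z$ and $\nabla f\equiv\xi'Y$ modulo the maximal ideal of $R$. As $\xi'$ is a unit, $f$ and $\nabla f$ form an $R$-basis of $\Phi_0^*V^+$. Hence $a,b\in R$.
\end{proof}

The next lemma is the key to uniqueness: the bound on the pole does not grow with $n$.

\begin{lem}\label{lem:double}
For $i=1,2$, let $\Phi_i$ be $Q_i$-supersingular, with $\Phi_i^*Q_i=Q_i$. If $\Phi_1\equiv\Phi_2\pmod{p^{n+1}}$ with $n\ge1$, then the reduction of $(\Phi_1-\Phi_2)/p^{n+1}$ has at most a double pole.
\end{lem}
\begin{proof}
We have $t_1\equiv t_2$ and $\lambda_1\equiv\lambda_2\pmod{p^n}$. By \eqref{eq:pullback},
\[
Q_1-Q_2\equiv p^2\lambda_1^2\,\Phi_1(Q_1-Q_2)\pmod{p^n},
\]
which forces $Q_1\equiv Q_2\pmod{p^n}$. Then \eqref{eq:eQ} gives
\[
t_1-t_2\equiv\frac1{\xi_1}-\frac1{\xi_2}=\frac{\xi_2-\xi_1}{\xi_1\xi_2}\pmod{p^{n+1}}.
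\]
It follows that $\xi_2-\xi_1\in R\cap p^nE=p^nR$. Dividing by $p^n$, we get the claim.
\end{proof}

\subsection{Existence of the canonical lift}

\begin{defi}\label{def:canonical}
Let $D$ be a combination of disjoint sections of $\cX$ with positive rational coefficients. A \emph{canonical lift} for $(\cX,D)$ is a Frobenius lift $\Phi$ on $X_0\setminus\Sigma$, where $\Sigma$ is a finite set disjoint from $\ol D$, such that:
\begin{enumerate}[label=(\alph*)]
\item\label{it:div} $\dv\lambda_\Phi=(p-1)\ol D-2\Sigma$;
\item\label{it:fix} $\Phi$ preserves the ideal of each section occurring in $D$;
\item\label{it:ss} for each $P\in\Sigma$ there is $Q\in R_P$ such that $\Phi$ is $Q$-supersingular and $\Phi^*Q=Q$.
\end{enumerate}
\end{defi}

\begin{prop}\label{prop:existence}
If $p\equiv1\pmod{M_\Delta}$ and $\Gamma<\Delta$ has good reduction at $p$, with model $\cX$, then $(\cX,D_\Gamma)$ has a canonical lift.
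\end{prop}
\begin{proof}
We first work on $\PP^1_W$. For $i\in\{0,1,\infty\}$, put $k_i=(p-1)/m_i$ and $\theta_i=(m_i^{-2}-1)/4$. Each $k_i$ is an even integer, so we can write $p-1-\sum k_i=2r$ with $r$ a positive integer. The hypergeometric projective connection
\[
Q=\frac{\theta_0}{z^2}+\frac{\theta_1}{(z-1)^2}+\frac{\theta_\infty-\theta_0-\theta_1}{z(z-1)}
\]
lies in $\theta_ix^{-2}+x^{-1}R_i$ when written in the parameter $x$ at $i$.

For $P\notin\{0,1,\infty\}$, call a lift of $E_P$ \emph{admissible} if it is $Q$-supersingular. Call a lift of $E_i$ admissible if, for some $v\in R_i$ with $v\equiv x^{k_i}\pmod p$,
\begin{equation}\label{eq:admissible}
\Phi(x)=x\,v^{m_i}\quad(m_i<\infty),\qquad\qquad\Phi(x)=x^p\,v\quad(m_i=\infty).
\end{equation}
Modulo $p^2$, this says exactly that $\ord_i\ol t\ge p-k_i$.

\medskip\noindent\emph{Step 1: the lift modulo $p^2$.}
The regular local lifts modulo $p^2$ that satisfy the last condition at $0,1,\infty$ form a torsor under the line bundle
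\[
\cN_0:=T^{\otimes p}\Big(-\sum(p-k_i)[i]\Big),\qquad\deg\cN_0=-1-2r .
\]
This is the torsor of splittings of an extension $0\to\cN_0\to\mathcal E\to\cO\to0$. Since $\mathcal E$ is a sum of two line bundles and has degree $-1-2r$, it contains a line bundle of degree at least $-r$. This line bundle cannot lie in $\cN_0$, so it maps isomorphically onto $\cO(-\Sigma)$ for an effective divisor $\Sigma=\sum a_PP$ of degree at most $r$. We obtain a rational section $\Phi$ of the torsor, with poles bounded by $\Sigma$.

From $\lambda=x^{p-1}+t'$ we get $\ord_i\lambda_\Phi\ge p-1-k_i-a_i$. At any other point $P$, the order of $\lambda_\Phi$ is at least $0$ if $a_P=0$, and at least $-a_P-1$ if $a_P>0$. Since $\sum(p-1-k_i)=2(p-1)+2r$, we find
\[
2(p-1)=\deg\dv\lambda_\Phi\ge2(p-1)+2r-\sum_ia_i-\sum_{\substack{P\ne0,1,\infty\\ a_P>0}}(a_P+1)\ge2(p-1)+2r-2\deg\Sigma .
\]
As $\deg\Sigma\le r$, equality holds everywhere. Thus $\Sigma$ is reduced of degree $r$ and avoids $0,1,\infty$, the function $\ol t$ has a simple pole at each point of $\Sigma$, and
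\begin{equation}\label{eq:divP1}
\dv\lambda_\Phi=\sum(p-1-k_i)[i]-2\Sigma .
\end{equation}

\medskip\noindent\emph{Step 2: the lift over $W$.}
Let $U$ be the complement of $\Sigma\cup\{0,1,\infty\}$. Suppose that, for some $n\ge2$, we have a lift $\Phi$ on $U$ and admissible lifts $\Phi_P$ of $E_P$, for $P\notin U$, with $\Phi\equiv\Phi_P\pmod{p^n}$. Step 1 and the bijectivity of $e_Q$ provide such data for $n=2$.

Let $h\in R_P$. At $P=i$, replacing $v$ by $v+p^nh$ changes $\Phi_P(x)$ by a unit constant times $p^nx^{p-k_i}h$, modulo $p^{n+1}$. At $P\in\Sigma$, replacing $\xi$ by $\xi+p^{n-1}h$ changes it by $-p^nh/\xi^2$, by \eqref{eq:eQ}. So, keeping $\Phi_P$ admissible, we can change it by $p^n$ times any element of the completed stalk at $P$ of $\cN:=\cN_0(2\Sigma)$. We can also change $\Phi$ by $p^n$ times any section of $\cN$ over $U$.

The obstruction to achieving $\Phi\equiv\Phi_P\pmod{p^{n+1}}$ for all $P\notin U$ therefore lies in $H^1(\PP^1,\cN)$. This group vanishes, since $\deg\cN=-1$. In the limit we get a lift $\Phi$ on $U$ that is admissible at every $P\notin U$. By \eqref{eq:admissible}, it extends across $0,1,\infty$.

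\medskip\noindent\emph{Step 3: $\Phi^*Q=Q$.}
The quadratic differential $\omega=(\Phi^*Q-Q)\,dz^2$ is regular on $U$, where $\lambda$ is a unit. It is regular at $\Sigma$ by Lemma \ref{lem:ss}. We claim that it has at most a simple pole at each $i$.

Suppose that $m=m_i$ is finite, and put $w^m=x$. Then $\Phi$ extends to $W[[w]]$ by $\Phi(w)=wv$. By \eqref{eq:divP1}, the order of $\lambda_\Phi$ in $w$ is $m(p-1-k_i)-(p-1)(m-1)=0$. Moreover, $Q$ is regular in the coordinate $w$, by \eqref{eq:change} and the identity $\{w^m,w\}=(1-m^2)/(2w^2)$. Hence $\omega$ is regular in $w$, which means that it has at most a simple pole in $x$.

Suppose that $m_i=\infty$. Then $\lambda=x^{p-1}v_1$, where $v_1=v+xv'/p$ is a unit of $R_i$ with $v_1(0)=v(0)$. Modulo $x^{-1}R_i$, Equation \eqref{eq:pullback} gives
\[
\Phi^*Q\equiv-\frac{p^2}{4x^2}+\frac{(p-1)^2}{4x^2}+\frac{p-1}{2x^2}=-\frac1{4x^2}\equiv Q .
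\]
This proves the claim. So, modulo every power of $p$, the differential $\omega$ is a global section of a line bundle of degree $-1$ on $\PP^1$. Hence $\omega=0$.

\medskip\noindent\emph{Step 4: passage to $\cX$.}
Over $U$ the map $\beta$ is \'etale, so $\Phi$ lifts uniquely to $\beta^{-1}(U)$. Condition \ref{it:ss} holds at $\beta^{-1}(\Sigma)$, where $\beta$ identifies the completed local rings. At a point where $x=y^e$, the lift is $y\mapsto yv^{m_i/e}$ or $y\mapsto y^pv^{1/e}$. So it extends across this point, and \ref{it:fix} holds. Finally, $\lambda_\Phi$ is compatible with pull-back, so its order at this point is
\[
e(p-1-k_i)-(p-1)(e-1)=(p-1)(1-e/m_i).
\]
Together with \eqref{eq:divP1}, this gives \ref{it:div}.
\end{proof}

\section{Modularity of the automorphism group}\label{sec:aut}

\begin{defi}
An isomorphism $u\colon X_{\Gamma_1}\to X_{\Gamma_2}$ is \emph{modular} if there is $\gamma\in\PSL_2(\RR)$ with $\gamma\Gamma_1\gamma^{-1}=\Gamma_2$ and $u(\Gamma_1\tau)=\Gamma_2\gamma\tau$ for all $\tau\in\HH$.
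\end{defi}

For subgroups of $\PSL_2(\ZZ)$, such a $\gamma$ lies in the commensurator $\PGL_2^+(\QQ)$, so this is the notion used in \cite{DLM26}. Since $\HH$ is the universal cover of the orbifold $(X_\Gamma,D_\Gamma)$, an isomorphism $u$ is modular if and only if $u^*D_{\Gamma_2}=D_{\Gamma_1}$.

\begin{prop}\label{prop:uniqueness}
Let $\cX$ be a smooth proper curve of genus $g$ over $W$. For $i=1,2$, suppose that $(\cX,D_i)$ has a canonical lift $\Phi_i$ and that $(p-1)\deg D_i<2g-2$. Then $\Phi_1=\Phi_2$ and $D_1=D_2$.
\end{prop}
\begin{proof}
Let $\Sigma_i$ be the finite set attached to $\Phi_i$. Taking degrees in Definition \ref{def:canonical}\ref{it:div}, we get
\begin{equation}\label{eq:few}
2\deg\Sigma_i=(p-1)(2g-2+\deg D_i)<p(2g-2)=-\deg T^{\otimes p}.
\end{equation}
By Lemma \ref{lem:ss}, the reduction of $(\Phi_1-\Phi_2)/p$ is a global section of $T^{\otimes p}(\Sigma_1+\Sigma_2)$. This line bundle has negative degree by \eqref{eq:few}, so $\Phi_1\equiv\Phi_2\pmod{p^2}$. Hence $\lambda_{\Phi_1}=\lambda_{\Phi_2}$. Comparing zeros and poles, we get $\ol D_1=\ol D_2$ and $\Sigma_1=\Sigma_2=:\Sigma$.

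Suppose that $\Phi_1\equiv\Phi_2\pmod{p^{n+1}}$ with $n\ge1$. By Lemma \ref{lem:double}, the reduction of $(\Phi_1-\Phi_2)/p^{n+1}$ is a global section of $T^{\otimes p}(2\Sigma)$. It vanishes, again by \eqref{eq:few}. By induction, $\Phi_1=\Phi_2=:\Phi$.

It remains to compare the sections $s_1$ of $D_1$ and $s_2$ of $D_2$ through a given point of $X_0$. Choose a parameter $x$ such that $s_1$ is $x=0$. Then $s_2$ is $x=a$ for some $a\in pW$. Condition \ref{it:fix} for $s_1$ gives $\Phi(x)=x^p+px\,h(x)$ with $h\in W[[x]]$. The same condition for $s_2$ says that $\Phi(x-a)$ vanishes at $x=a$, that is,
\[
\sigma(a)=a^p+pa\,h(a),
\]
where $\sigma$ is the Frobenius of $W$. If $a\ne0$, the right side has larger valuation than the left. Hence $a=0$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
For $i=1,2$, let $\Gamma_i$ be a finite index subgroup of a triangle group $\Delta_i$. Suppose that there is a prime $p$ such that, for both $i$, we have $p\equiv1\pmod{M_{\Delta_i}}$, the group $\Gamma_i$ has good reduction at $p$, and $\delta(\Gamma_i)<1/p$. Then every isomorphism $X_{\Gamma_1}\to X_{\Gamma_2}$ is modular.
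\end{thm}
\begin{proof}
Let $u$ be an isomorphism, and let $\cX_i$ be the two models. The genus is at least $2$, so the scheme $\mathrm{Isom}_W(\cX_1,\cX_2)$ is finite and unramified over $W$ \cite[Theorem~1.11]{DM69}. As $W$ is strictly henselian, $u$ comes from an isomorphism $\cX_1\to\cX_2$ over $W$. By Proposition \ref{prop:existence}, both $(\cX_1,D_{\Gamma_1})$ and $(\cX_1,u^*D_{\Gamma_2})$ have canonical lifts. Proposition \ref{prop:uniqueness} then gives $u^*D_{\Gamma_2}=D_{\Gamma_1}$.
\end{proof}

Taking $\Delta_1=\Delta_2=\Delta(\infty,\infty,\infty)$, we get a uniqueness theorem for Belyi maps of small degree.

\begin{cor}
Let $\beta_1,\beta_2$ be Belyi maps on a curve of genus $g\ge2$, whose monodromy groups have order prime to an odd prime $p$. If both have degree less than $\frac p{p-1}(2g-2)$, then $\beta_1^{-1}\{0,1,\infty\}=\beta_2^{-1}\{0,1,\infty\}$.
\end{cor}

\section{Modularity of virtual automorphisms}\label{sec:virtual}

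In this section $g\ge2$. We write $X_\Gamma=\Lambda\backslash\HH$, with $\Lambda$ cocompact and torsion-free, and we let $\widetilde D$ be the pull-back of $D_\Gamma$ under this second uniformization.

\begin{defi}
A \emph{virtual automorphism} of $X_\Gamma$ is a pair of finite \'etale maps $\alpha_1,\alpha_2\colon Y\to X_\Gamma$, with $Y$ connected. It is \emph{modular} if the image of $Y$ in $X_\Gamma\times X_\Gamma$ is the closure of $\{(\Gamma\tau,\Gamma\gamma\tau):\tau\in\HH\}$, for some $\gamma\in\PSL_2(\RR)$ commensurating $\Gamma$.
\end{defi}

If $\alpha_1^*D_\Gamma=\alpha_2^*D_\Gamma$, then the pair is modular. Indeed, composing the universal cover of the orbifold $(Y,\alpha_1^*D_\Gamma)$ with $\alpha_1$ and $\alpha_2$ gives two universal covers of $(X_\Gamma,D_\Gamma)$, and these differ by some such $\gamma$. On the other hand, every virtual automorphism is induced by an element of the commensurator $\mathrm{Comm}(\Lambda)$. So it is enough to show that $\mathrm{Comm}(\Lambda)$ preserves $\widetilde D$.

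We use the following facts from \cite[Exp.~X]{SGA1}. Let $\cX$ be a smooth proper curve over $W$. A Galois \'etale cover of $\cX_\CC$ of degree prime to $p$ comes from a finite \'etale cover of $\cX$. So does any finite \'etale cover of $\cX_{W'}$, for $W'$ the ring of integers of a finite extension of $W[1/p]$.

Notice also that a connected \'etale cover of $X_\Gamma$ is of the form $X_{\Gamma'}$ for some $\Gamma'<\Gamma$. The divisor $D_{\Gamma'}$ is the pull-back of $D_\Gamma$, so $\delta(\Gamma')=\delta(\Gamma)$. If $\Gamma$ has good reduction and the cover comes from a finite \'etale cover of the model, then $\Gamma'$ has good reduction.

We start with a prime-to-$p$ form of the Fenchel--Fox theorem.

\begin{lem}\label{lem:fenchel}
Let $p\ge5$. A cocompact Fuchsian group with no element of order $p$ has a torsion-free normal subgroup of finite index prime to $p$.
\end{lem}
\begin{proof}
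Take the standard presentation, with elliptic generators $x_j$ of orders $n_j$. It suffices to find, for each $j$, a homomorphism to a finite group of order prime to $p$ in which $x_j$ keeps its order.

If the quotient of $\HH$ has positive genus, use the Heisenberg group over $\ZZ/n_j\ZZ$. Send one pair of hyperbolic generators to its standard generators, $x_j$ to the inverse of their commutator, and all other generators to $1$.

If the genus is zero, keep $x_j$ and two other elliptic generators, renumber them $x_1,x_2,x_3$, and send the rest to $1$. Choose a prime $\ell$ with $\ell\equiv1\pmod{2n_1n_2n_3}$ and $\ell\equiv2\pmod p$. Then $p\nmid|\PSL_2(\FF_\ell)|$. Let $\zeta_j\in\FF_\ell^\times$ have order $2n_j$, and send
\[
x_1\mapsto\begin{pmatrix}\zeta_1&1\\0&\zeta_1^{-1}\end{pmatrix},\qquad
x_2\mapsto\begin{pmatrix}\zeta_2&0\\c&\zeta_2^{-1}\end{pmatrix},
\]
with $c$ chosen so that the product has trace $\zeta_3+\zeta_3^{-1}$. The images of $x_1$, $x_2$ and $x_3=(x_1x_2)^{-1}$ in $\PSL_2(\FF_\ell)$ have orders $n_1,n_2,n_3$.
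\end{proof}

\begin{lem}\label{lem:overgroup}
Let $p\ge5$ with $p\equiv1\pmod{M_\Delta}$. Suppose that $\Gamma$ has good reduction at $p$ and that $\delta(\Gamma)<1/p$. Then every Fuchsian group $\Lambda'\supset\Lambda$ with $p\nmid[\Lambda':\Lambda]$ preserves $\widetilde D$.
\end{lem}
\begin{proof}
Finite subgroups of $\Lambda'$ act freely on $\Lambda'/\Lambda$, so they have order prime to $p$. Let $\Theta\triangleleft\Lambda'$ be given by Lemma \ref{lem:fenchel}, and put $X'=(\Lambda\cap\Theta)\backslash\HH$ and $C=\Theta\backslash\HH$. The cover $X'\to X_\Gamma$ is Galois of degree prime to $p$, so it comes from a finite \'etale cover $\cX'\to\cX$. The cover $f\colon X'\to C$ is \'etale, and its degree $[\Lambda\Theta:\Lambda]$ is prime to $p$.

Choose $W'$ so that $C$, $f$ and the automorphisms of $C$ are defined over its fraction field. By \cite[Corollary~4.10]{LL99}, a curve of positive genus dominated by a curve with a smooth model also has a smooth model, and the map extends to a finite map of the models. So $f$ extends to a finite map $\cX'_{W'}\to\mathcal C$, with $\mathcal C$ smooth. On special fibers this map is separable, since its degree is prime to $p$. It is then unramified by the Riemann--Hurwitz formula. Hence $\cX'_{W'}\to\mathcal C$ is \'etale.

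Every $\alpha\in\Lambda'/\Theta$ extends to an automorphism of $\mathcal C$. Let $\mathcal Y\to\mathcal C$ be the smallest Galois \'etale cover dominating all the covers $\alpha\circ f$. Its complex fiber is $Y=\Lambda_0\backslash\HH$, where $\Lambda_0$ is the intersection of the $\Lambda'$-conjugates of $\Lambda\cap\Theta$. The curve $\mathcal Y$ is finite \'etale over $\cX'_{W'}$, hence over $\cX_{W'}$. So $Y=X_{\Gamma'}$, where $\Gamma'$ has good reduction at $p$ and $\delta(\Gamma')<1/p$. By Theorem \ref{thm:main}, the group $\Lambda'/\Lambda_0$ of automorphisms of $Y$ preserves $D_{\Gamma'}$, whose pull-back to $\HH$ is $\widetilde D$.
\end{proof}

\begin{thm}\label{thm:virtual}
There is an absolute constant $L\ge1$ with the following property. Let $N\ge\max(d,3)$ be an integer such that $\Gamma$ has good reduction at every odd prime $p\nmid N$; for example, $N=|G|$ if $d\ge3$. Suppose that
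\[
\delta(\Gamma)\le(M_\Delta\log N)^{-L}.
\]
Then all virtual automorphisms of $X_\Gamma$ are modular, and in particular all automorphisms are. If moreover $D_\Gamma\ne0$, then $\Lambda$ is not arithmetic.
\end{thm}
\begin{proof}
We may assume that $D_\Gamma\ne0$. Write $M=M_\Delta$.

\medskip\noindent\emph{Choice of a prime.}
By the quantitative form of Linnik's theorem \cite[Corollary~18.8]{IK04}, the sum of $\log p$ over the primes $p\le x$ with $p\equiv1\pmod M$ is $\gg x/M^2$, once $x$ exceeds a fixed power of $M$. So, for every integer $A\ge3$, there is a prime $p\equiv1\pmod M$ with $p\nmid A$ and $p\le(M\log A)^{O(1)}$.

The covolume of $\Lambda$ is at most $2\pi d\le2\pi N$. Hence every Fuchsian group $\Lambda'\supset\Lambda$ has $[\Lambda':\Lambda]\le42N$. If $\Lambda$ is arithmetic, defined by a quaternion algebra over a field $F$, put $\nu=[F:\QQ]$; otherwise put $\nu=1$. The degree of $F$ is at most logarithmic in the covolume (\cite{CF86}; see \cite[Lemma~3.1]{BGLS10}), so $\nu\ll\log N$.

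Take $A=6N\,[\Lambda':\Lambda]\,(2\nu+1)!$, so that $\log A\ll(\log N)^2$. If $L$ is large enough, we find for each $\Lambda'$ a prime $p>2\nu+1$ satisfying all the hypotheses of Lemma \ref{lem:overgroup}.

\medskip\noindent\emph{The non-arithmetic case.}
If $\Lambda$ is not arithmetic, then $\mathrm{Comm}(\Lambda)$ is a Fuchsian group, by Margulis' theorem \cite[Chapter~IX]{Mar91}. It preserves $\widetilde D$ by Lemma \ref{lem:overgroup}, as desired.

\medskip\noindent\emph{The arithmetic case does not occur.}
Suppose that $\Lambda$ is arithmetic. We use the description of its commensurability class in \cite{Bor81} and \cite[Section~11.4]{MR03}. For each prime $\mathfrak r$ of $F$ at which the quaternion algebra splits, $\mathrm{Comm}(\Lambda)$ acts on the Bruhat--Tits tree at $\mathfrak r$. The group $\Lambda$ fixes a vertex or an edge midpoint $v_{\mathfrak r}$. For almost all $\mathfrak r$, we can take $v_{\mathfrak r}$ to be the vertex of one fixed maximal order. The stabilizer $\Lambda'$ of the family $(v_{\mathfrak r})$ in $\mathrm{Comm}(\Lambda)$ is a Fuchsian group containing $\Lambda$. Choose $p$ for $\Lambda'$ as above.

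Since $p>2\nu+1$, we have $[F(\zeta_p):F]>2$. By Chebotarev's theorem, there is a prime $\mathfrak q$ such that $v_{\mathfrak q}$ is a vertex and the norm $q$ of $\mathfrak q$ is not $0$ or $\pm1$ modulo $p$. Let $\Lambda''$ be the stabilizer of the family obtained by replacing $v_{\mathfrak q}$ with a neighbor $v'_{\mathfrak q}$. By strong approximation, $\Lambda'$ is transitive on the neighbors of $v_{\mathfrak q}$, and $\Lambda''$ is transitive on those of $v'_{\mathfrak q}$. In particular, $\Lambda'\cap\Lambda''$ has index $q+1$ in both groups.

Let $\Lambda_1\triangleleft\Lambda$ be the kernel of the action on the neighbors of $v_{\mathfrak q}$. Then $\Lambda/\Lambda_1$ embeds in $\PGL_2(\FF_q)$, which has order prime to $p$. So $\Lambda_1\backslash\HH=X_{\Gamma'}$, where $\Gamma'$ has good reduction at $p$ and the same defect as $\Gamma$. Moreover, $\Lambda_1\subset\Lambda'\cap\Lambda''$, and $[\Lambda'':\Lambda_1]=[\Lambda':\Lambda_1]$ is prime to $p$. Lemma \ref{lem:overgroup}, applied to $\Gamma'$, shows that both $\Lambda'$ and $\Lambda''$ preserve $\widetilde D$.

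The support of $\widetilde D$ is an infinite, locally finite subset of $\HH$, so the stabilizer of $\widetilde D$ is discrete. It contains $\Lambda$ with finite index, hence it fixes a point of the tree at $\mathfrak q$. But the only fixed point of $\Lambda'$ is $v_{\mathfrak q}$, and the only fixed point of $\Lambda''$ is $v'_{\mathfrak q}$. This is a contradiction.
\end{proof}

\section{Explicit families}\label{sec:families}

Cusps and elliptic points correspond to cycles of the monodromy permutations. So we can bound the defect by counting fixed points.

\subsection{Congruence subgroups}

\begin{thm}\label{thm:congruence}
There is an integer $g_0$ such that, for every congruence subgroup $\Gamma<\PSL_2(\ZZ)$ of genus at least $g_0$, all automorphisms and all virtual automorphisms of $X_\Gamma$ are modular. Moreover, the cocompact Fuchsian group uniformizing $X_\Gamma$ is not arithmetic.
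\end{thm}
\begin{proof}
The level of $\Gamma$ is one of its cusp widths \cite{Lar82}, so it is at most $d$, and $|G|\le d^3$. Since $d$ tends to infinity with $g$, and $D_\Gamma\neq0$, Theorem \ref{thm:virtual} reduces us to proving that $\delta(\Gamma)\ll d^{-1/45}$.

Put $\gamma_\infty=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Let $\rho$ be an irreducible representation of $\SL_2(\ZZ/n\ZZ)$ of exact level $n$. It is a tensor product of representations $\rho_\ell$ of exact level $\ell^a$, for $\ell^a\,\|\,n$. The kernel of reduction from level $\ell^a$ to level $\ell^{a-1}$ is generated by the conjugates of $\gamma_\infty^{\ell^{a-1}}$. So $\rho_\ell(\gamma_\infty)$ has an eigenvalue of order $\ell^a$. Since $\gamma_\infty$ is conjugate to $\gamma_\infty^{b^2}$ for every unit $b$, we get $\dim\rho_\ell\ge\varphi(\ell^a)/4$. Therefore $\dim\rho\ge n^{1-o(1)}$.

Let $\gamma$ be either $\gamma_\infty^j$ with $j\ge1$, or one of the two elliptic generators, in which case we put $j=1$. We claim that its centralizer in $\SL_2(\ZZ/n\ZZ)$ has order at most $j^3n^{1+o(1)}$. If $j=1$, the centralizer consists of the elements of determinant $1$ in $(\ZZ/n\ZZ)[\gamma]$, and there are $O(\ell^a)$ of them modulo $\ell^a$. A matrix commuting with $\gamma_\infty^j$ modulo $n$ commutes with $\gamma_\infty$ modulo $n/\gcd(n,j)$, which gives the general case.

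By the orthogonality relations, $|\operatorname{tr}\rho(\gamma)|^2$ is at most the order of the centralizer. Hence
\[
|\operatorname{tr}\rho(\gamma)|\ll j^{3/2}n^{-1/3}\dim\rho .
\]
In the permutation representation on the $d$ cosets, each $\rho$ occurs at most $\dim\rho$ times. So the constituents of level at most $d^{1/5}$ have total dimension at most $\sum_{n\le d^{1/5}}n^3\le d^{4/5}$. It follows that $\gamma$ fixes $\ll j^{3/2}d^{14/15}$ cosets.

Thus there are $\ll d^{14/15}$ elliptic points, and $\ll j^{1/2}d^{14/15}$ cusps of width $j$. Separating the widths at $B=d^{1/45}$, we obtain
\[
\deg D_\Gamma\ll d/B+B^{3/2}d^{14/15}\ll d^{44/45}.
\]
Since $\delta(\Gamma)=6\deg D_\Gamma/d$, this is the required bound.
\end{proof}

We have not computed a value for $g_0$.

\subsection{Monodromy groups of Lie type}

For a permutation group $G$, let $\varepsilon(G)$ be the largest proportion of points fixed by a non-trivial element.

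\begin{thm}\label{thm:fpr}
There is an absolute constant $L'$ with the following property. Let $\beta\colon X\to\PP^1$ be a Belyi map on a curve of genus at least $2$, with monodromy group $G$ and local monodromies of orders $n_0,n_1,n_\infty$. Suppose that $\varepsilon(G)\le(\log|G|)^{-L'}$. Then $\beta$ is the map $X_\Gamma\to X_\Delta$ for a triangle group $\Delta(m_0,m_1,m_\infty)$ with $m_i\in\{n_i,\infty\}$, such that all virtual automorphisms of $X_\Gamma$ are modular. One can take $m_i=n_i$ whenever $n_i\le\log|G|$, and $m_i=\infty$ whenever $n_i>(\log|G|)^{L'}$.
\end{thm}
\begin{proof}
Since $g\ge2$, we have $n_i\ge2$ and $|G|\ge d\ge5$. Put $B_0=(\log|G|)^2>2$ and $B_{j+1}=B_j^{5L+8}$. Take $L'=4(5L+8)^4$, so that $\varepsilon(G)\le B_4^{-2}$.

For some $j\in\{0,1,2,3\}$, the interval $(B_j,B_{j+1}]$ contains none of the $n_i$. Put $m_i=n_i$ if $n_i\le B_j$, and $m_i=\infty$ otherwise. The inequality $2g-2\le d\chi$ shows that $\chi>0$. So $\beta$ is the map $X_\Gamma\to X_\Delta$ for a subgroup $\Gamma$ of $\Delta=\Delta(m_0,m_1,m_\infty)$.

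The points of $D_\Gamma$ above $i$ are the cycles of length less than $m_i$ of the local monodromy $\gamma_i$. At most $d/B_{j+1}$ of them have length at least $B_{j+1}$. Any other one has length $e<n_i$, so it is made of fixed points of $\gamma_i^e\ne1$. There are at most $B_{j+1}\varepsilon(G)d\le d/B_{j+1}$ such cycles. Since $\chi\ge1/42$ and $M_\Delta\log|G|\le 2B_j^4\le B_j^5$, we get
\[
\delta(\Gamma)\le252/B_{j+1}\le B_j^{-5L}\le(M_\Delta\log|G|)^{-L},
\]
and Theorem \ref{thm:virtual} applies.
\end{proof}

\begin{cor}\label{cor:lie}
For every $r$ there is $q_0$ such that the conclusion of Theorem \ref{thm:fpr} holds for every Belyi map on a curve of genus at least $2$ whose monodromy group is almost simple of Lie type, of rank at most $r$, over $\FF_q$ with $q\ge q_0$.
\end{cor}
\begin{proof}
We have $\log|G|\ll_r\log q$, so it is enough to prove that $\varepsilon(G)\ll q^{-1/5}$. If $q\ge4$ and the socle is not of type $\PSL_2$, then $\varepsilon(G)\le4/(3q)$ by a theorem of Liebeck and Saxl \cite[Theorem~1]{LS91}.

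Suppose that the socle is $\PSL_2(\FF_q)$. It has index $O(\log q)$, and every non-trivial element of $G$ has centralizer of order $O(q^{3/2}\log q)$. An irreducible representation that is non-trivial on the socle has dimension at least $(q-1)/2$. So its character ratios at non-trivial elements are $O(q^{-1/5})$. The other constituents of the permutation representation have total dimension $O(\log q)$, while $d\ge(q-1)/2$. The bound follows.
\end{proof}

For a fixed triangle group, this covers the triangular modular curves of Clark and Voight \cite{CV19} of large prime level, together with their quotients by all subgroups not containing the socle.

\subsection{Exceptional automorphisms in large genus}

Finally, we show that the bound on the defect cannot be replaced by a bound on the genus.

\begin{prop}\label{prop:examples}
Let $n\in\{4,5,6,7,8,9,12,15\}$. There are subgroups $\Gamma<\Delta(\infty,\infty,\infty)<\PSL_2(\ZZ)$ of arbitrarily large genus, with all ramification indices over $0,1,\infty$ equal to $n$, such that $X_\Gamma$ has an exceptional automorphism.
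\end{prop}
\begin{proof}
For these $n$, the group $\Delta_n=\Delta(n,n,n)$ is arithmetic \cite{Tak77}, so its commensurator is dense. Let $\Lambda^*$ be the stabilizer of its set of elliptic fixed points, which is a Fuchsian group. By density, some conjugate $\Lambda'$ of $\Delta_n$ is commensurable with $\Delta_n$ and has an elliptic fixed point that is not one of $\Lambda^*$. In particular, $\Lambda'\not\subset\Lambda^*$.

Choose a torsion-free subgroup $\Lambda<\Delta_n$ that is normal in $\Lambda'$, of arbitrarily large finite index. Let $\Gamma$ be its inverse image under $\Delta(\infty,\infty,\infty)\to\Delta_n$. Then $X_\Gamma=\Lambda\backslash\HH$, and the cusps are the images of the elliptic fixed points of $\Delta_n$. The group $\Lambda'/\Lambda$ does not preserve them.
\end{proof}

\begin{rem}
A subgroup of $\Delta(\infty,\infty,\infty)$ with all ramification indices equal to $n\ge4$ has defect $3/n$, and good reduction at $p$ requires $p\nmid n$. There is an odd prime $p\nmid n$ with $3/n<1/p$ exactly when $n$ is not one of the eight values above. So, in this family, the numerical conditions of Theorem \ref{thm:main} exclude precisely the values of $n$ in Takeuchi's list.
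\end{rem}

\end{document}
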